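\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\title{Symplectic balls, area and the shortest closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Gromov width of the disk cotangent bundle of any closed Riemannian surface is at least half the length $\ell$ of its shortest closed geodesic. No curvature bound or symmetry is assumed. We also find sharp lower bounds for the Gromov width in terms of the injectivity radius and of antipodal maps. Moreover, we show that every Riemannian two-sphere satisfies $\ell^2\le 8\area$, which lowers the constant in the Calabi--Croke problem from $32$ to $8$. On the sphere, both bounds involving $\ell$ come from an additive degree for loops shorter than $\ell$. The embeddings are defined by generating functions obtained from a linear elliptic equation.
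\end{abstract}

\section{Introduction}

A basic problem in symplectic topology is to compare the size of a domain with the actions of the closed characteristics on its boundary. For the disk cotangent bundle $D^*\Sigma=\{p\in T^*\Sigma\mid\Vert p\Vert\le1\}$ of a closed Riemannian surface $\Sigma$, these actions are the lengths of the closed geodesics.

In \cite{FR}, Ferreira and Ramos computed the Gromov width of $D^*\Sigma$ for the round $S^2$ and $\R P^2$. This was followed by computations for ellipsoids and Zoll spheres of revolution \cite{FRV} and for flat tori, see \cite{BBZ}. In each case the answer is expressed through lengths of closed geodesics, and the construction of the ball relies on the symmetry of the metric. The goal of this article is to bound the Gromov width and the volume of $D^*\Sigma$ from below by the minimal action for an \emph{arbitrary} metric.

Let $B(a)=\{z\in\R^4\mid\pi\Vert z\Vert^2\le a\}$. The Gromov width $c_{Gr}(D^*\Sigma)$ is the supremum of the numbers $a$ for which there is a symplectic embedding $(B(a),\omega_0)\hookrightarrow(D^*\Sigma,\omega_{can})$. All surfaces are connected and all metrics are smooth. We write $d$ for the distance, $\inj$ for the injectivity radius and $\ell$ for the length of a shortest nonconstant closed geodesic. If $\Sigma$ is not simply connected, $\sys$ is the length of a shortest noncontractible loop. Here is our first main result.

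\begin{theorem}\label{thm:width}
For every closed Riemannian surface $\Sigma$,
\[c_{Gr}(D^*\Sigma)\ge\frac{\ell}{2}.\]
Moreover,
\begin{enumerate}[label=(\roman*)]
\item $c_{Gr}(D^*\Sigma)\ge2\inj$,
\item $c_{Gr}(D^*\Sigma)\ge2\min_x d(x,\alpha(x))$ if $\Sigma$ is a sphere and $\alpha\colon\Sigma\to\Sigma$ is continuous,
\item $c_{Gr}(D^*\Sigma)\ge\sys$ if $\Sigma$ is not a sphere.
\end{enumerate}
\end{theorem}

\begin{rmk}
By \cite[Theorem 1.1]{FR}, equality holds in (i) and (ii) for the round sphere with its antipodal map. For positively curved spheres, Bimmermann and Sohn \cite{BS} proved that the Hofer--Zehnder capacity of $D^*S^2$ is at most $2\ell$. So in that case $\ell/2\le c_{Gr}\le c_{HZ}\le2\ell$.
\end{rmk}

The symplectic volume of $D^*\Sigma$ is $\pi\area(\Sigma)$. Hence Theorem \ref{thm:width} implies $\ell^2\le8\pi\area(S^2)$. Our second main result is a stronger estimate.

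\begin{theorem}\label{thm:area}
For every Riemannian metric on $S^2$,
\[\ell^2\le8\area(S^2)=\frac{8}{\pi}\vol(D^*S^2).\]
\end{theorem}

The best constant $C$ in the inequality $\ell^2\le C\area(S^2)$ is conjectured by Calabi and Croke to be $2\sqrt3$. Croke \cite{Croke} proved the inequality with $C=31^2$. This was lowered to $144$ by Sabourau \cite{Sab}, to $64$ by Nabutovsky--Rotman \cite{NR} and to $32$ by Rotman \cite{Rot}. As far as we know, $32$ has been the record since 2006. The value $8$ was obtained by Calabi--Cao \cite{CC} for convex surfaces. Under pinching assumptions there are better bounds, proved by symplectic methods, see \cite{ABHS,Fer}.

Theorems \ref{thm:width} and \ref{thm:area} have no analogue for general fiberwise star-shaped domains in $T^*\Sigma$. Indeed, such a domain can have minimal action $1$ and arbitrarily small volume \cite{ABHS2}.

The proof of Theorem \ref{thm:width} has a Riemannian part and a symplectic part. To state them, we call a curve \emph{polygonal} if it consists of finitely many geodesic segments. A \emph{polygon} is an embedded closed disk $P\subset\Sigma$ with polygonal boundary. A \emph{chord} of $P$ is a simple polygonal arc in $P$ which meets $\partial P$ exactly at its two endpoints. We denote by $|c|$ the length of a curve $c$, and by $|\xi-\xi'|$ the distance in the circle $\R/a\Z$. We say that $P$ is an \emph{$(a,\eta)$-filling} if there is a homeomorphism $\phi\colon\partial P\to\R/a\Z$ such that
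\begin{equation}\label{eq:filling}
|c|\ge|\phi(x)-\phi(y)|-\eta\qquad\text{for every chord $c$ from $x$ to $y$.}
\end{equation}
The model is the unit hemisphere, which is a $(2\pi,0)$-filling.

\begin{theorem}\label{thm:fillings}
Let $a>0$. A closed Riemannian surface $\Sigma$ contains an $(a,\eta)$-filling for every $\eta>0$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\Sigma$ is a sphere and $a=\ell/2$,
\item $\Sigma$ is a sphere and $a=2\inj$, or $a=2\min_xd(x,\alpha(x))$ for a continuous map $\alpha\colon\Sigma\to\Sigma$,
\item $\Sigma$ is not a sphere and $a<\sys$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ball}
Given $0<a'<a$, there exists $\eta>0$ such that $B(a')$ embeds symplectically into $D^*(\inte P)$ for every $(a,\eta)$-filling $P$ in any Riemannian surface.
\end{theorem}

Theorem \ref{thm:ball} is a symplectic version of the fact that the hemisphere has the least area among the disks that fill a circle isometrically. That fact follows from Pu's inequality, see \cite{Gromov}. Our generating function is modeled on the distance-like functions in Ivanov's proof of it \cite{Ivanov}.

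\begin{proof}[Proof of Theorem \ref{thm:width}]
By Theorem \ref{thm:ball}, we have $c_{Gr}(D^*\Sigma)\ge a$ for each number $a$ in Theorem \ref{thm:fillings}. This gives all the claims about spheres, as well as (iii). If $\Sigma$ is not a sphere, then $\sys\ge\ell\ge2\inj$, so the remaining claims follow from (iii).
\end{proof}

\begin{rmk}
We do not expect the constants $1/2$ and $8$ to be optimal. It is natural to ask whether $c_{Gr}(D^*S^2)\ge\ell$ for every metric. This would be sharp and would give $C=2\pi$, but we were not able to prove it. We also obtain no upper bounds. In particular, we do not determine the Gromov width for orientable hyperbolic surfaces, whose ECH capacities are infinite \cite{Beiner}.
\end{rmk}

\noindent{\bf Structure of the paper:} In Section 2, we explain how to find fillings and we prove Theorem \ref{thm:fillings}(b) and (c). In Section 3, we define a degree for short loops and deduce Theorem \ref{thm:fillings}(a). In Section 4, we use this degree to prove Theorem \ref{thm:area}. Finally, Section 5 contains the proof of Theorem \ref{thm:ball}.

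\section{Tangles and fillings}

\subsection{Tangles}

Fix a metric on $S^2$. A \emph{theta graph} is a union of three simple polygonal arcs which have the same two endpoints and are otherwise disjoint. It cuts $S^2$ into three polygons, which we call its faces. The following definition is adapted from graph theory, where it is due to Robertson--Seymour \cite{RS}.

A \emph{tangle of order $a$} is a collection of polygons of perimeter less than $a$, called \emph{small}, with the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item Every simple closed polygonal curve of length less than $a$ bounds exactly one small polygon.
\item No theta graph has three small faces.
\item Every point has an open neighborhood in which all polygons of perimeter less than $a$ are small.
\end{enumerate}
A polygon is \emph{big} if its perimeter is less than $a$ and it is not small. It follows from (T1) and (T2) that
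\begin{equation}\label{eq:cut}
\parbox{0.85\textwidth}{if a chord cuts a big polygon into two polygons of perimeter less than $a$, then at least one of them is big.}
\end{equation}

\subsection{From a tangle to a filling}

The next proof follows the extremal argument of Alon--Seymour--Thomas for planar separators \cite{AST}.

\begin{prop}\label{prop:tangle}
If $S^2$ has a tangle of order $a$, then it contains an $(a,2\eta)$-filling for every $\eta\in(0,a)$.
\end{prop}

\begin{proof}
Cover $S^2$ by finitely many compact sets $V_1,\dots,V_m$ such that each $V_i$ lies in the interior of a polygon $V_i'$ of perimeter less than $\eta$, contained in a neighborhood as in (T3). The polygons $S^2\setminus\inte V_i'$ are big. Among all big polygons, let $P$ be one that meets the least number of the sets $V_i$.

We claim that every big polygon $P'\subset P$ has perimeter at least $a-\eta$. Suppose that $|\partial P'|<a-\eta$ and choose $i$ such that $V_i$ meets $\partial P'$. It is enough to find a big polygon in $P'$ that misses $V_i$, since this contradicts the choice of $P$. After perturbing $V_i'$, we may assume that $\partial V_i'$ and $\partial P'$ are in general position.

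If these two curves are disjoint, then $\partial P'\subset\inte V_i'$. By (T3), $P'$ is not contained in $V_i'$. So it contains the big polygon $S^2\setminus\inte V_i'$, which misses $V_i$.

Otherwise $\partial V_i'\cap P'$ is a finite union of disjoint chords of $P'$, of total length less than $\eta$. Cut along these chords one at a time. Every piece has perimeter less than $|\partial P'|+\eta<a$, so by \eqref{eq:cut} we can keep a big piece at each step. The last piece is either contained in $V_i'$ or disjoint from $\inte V_i'$. The first option is excluded by (T3), and the claim is proved.

In particular, $L=|\partial P|$ lies in $[a-\eta,a)$. Let $c$ be a chord of $P$ whose endpoints $x,y$ divide $\partial P$ into arcs of lengths $s\le L-s$. If $|c|<s-\eta$, then $c$ cuts $P$ into two polygons of perimeter less than $L-\eta<a-\eta$. One of them is big, which contradicts the claim. Hence $|c|\ge s-\eta$. Let $\phi\colon\partial P\to\R/a\Z$ be the arclength multiplied by $a/L$. Then
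\[|\phi(x)-\phi(y)|=\frac{sa}{L}\le s+\frac\eta2\le|c|+2\eta.\qedhere\]
\end{proof}

\subsection{Example: antipodal maps}

For planar graphs, the relation between tangles and antipodes goes back to Seymour--Thomas \cite{ST}.

\begin{proof}[Proof of Theorem \ref{thm:fillings}(b)]
We treat both cases at once, using a bundle $\pi\colon E\to S^2$ with connected fibers and a continuous map $\alpha\colon E\to S^2$ such that
\[d(\pi(e),\alpha(e))\ge a/2\qquad\text{for all }e\in E.\]
In the second case, $E=S^2$ and $\alpha$ is the given map. In the first case, $E$ is the unit tangent bundle and $\alpha(e)$ is the cut point of the geodesic with initial vector $e$.

Let $c$ be a simple closed polygonal curve with $|c|<a$. Its diameter is less than $a/2$, so the connected set $\alpha(\pi^{-1}(c))$ is disjoint from $c$. Of the two polygons bounded by $c$, we call small the one that misses this set. Then (T1) holds. Property (T3) holds in any open set of diameter less than $a/2$. If $\pi(e)$ is a vertex of a theta graph, then $\alpha(e)$ lies in no small face of this graph, and (T2) follows. Now we apply Proposition \ref{prop:tangle}.
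\end{proof}

\subsection{Surfaces with nontrivial fundamental group}

\begin{proof}[Proof of Theorem \ref{thm:fillings}(c)]
Let $\gamma$ be a shortest noncontractible loop, parametrized by arclength. It is a simple closed geodesic. Set $o=\gamma(0)$ and $r=a/2<\sys/2$. Choose a compact connected subsurface $N$ with polygonal boundary which contains the closed ball of radius $r$ about $o$ in its interior and lies in the open ball of radius $\sys/2$ about $o$.

Every loop in $N$ is homotopic in $\Sigma$ to a product of loops at $o$ of length less than $\sys$. So it is contractible. Thus each component of $\partial N$ bounds a disk. One of these disks, say $P_0$, contains $N$. Otherwise $\Sigma$ would be obtained by attaching disks to $N$, and it would be simply connected.

Since $\gamma$ is not contained in $P_0$, the arc of $\gamma$ through $o$ up to its first contacts with $\partial P_0$ is a chord $T$. It contains $\gamma([-r,r])$ in its interior. Let $P$ be one of the two polygons into which $T$ cuts $P_0$. Define $\phi_0\colon\partial P\to\R/a\Z$ by $\phi_0(\gamma(t))=t$ for $|t|\le r$ and by $\phi_0=r$ elsewhere.

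A chord of $P$ with both endpoints on $T$ is homotopic to the subarc of $T$ between them. By the minimality of $\gamma$, it is at least as long as this subarc. A chord from $\gamma(t)$, $|t|\le r$, to a point of $\partial P_0$ has length at least $r-|t|$. Therefore $\phi_0$ satisfies \eqref{eq:filling} with $\eta=0$. Since $\phi_0$ is a uniform limit of homeomorphisms, $P$ is an $(a,\eta)$-filling for every $\eta>0$.
\end{proof}

\section{The degree of a short loop}

In this section and in the next one, we fix a metric on $S^2$. All paths and loops are Lipschitz, and $\bar\sigma$ denotes the reverse of a path $\sigma$.

\subsection{Short homotopies}

A \emph{bouquet} is a pair of loops with a common base point. Its length is the sum of the two lengths. A homotopy of loops or of bouquets is \emph{short} if the lengths stay below a constant less than $\ell$. The base point is allowed to move. The use of figure-eight curves in the next lemma comes from \cite{CC,NR,Sab}.

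\begin{lemma}\label{lem:bouquet}
Every bouquet of length less than $\ell$ can be contracted to a point by a short homotopy.
\end{lemma}

\begin{proof}
Let $m<\ell$ be the infimum of the length among the bouquets that can be reached from the given one by short homotopies. Take a minimizing sequence and an integer $n>2\ell/\inj$. Parametrize each loop with constant speed, divide it into $n$ equal arcs and replace each arc by the minimizing segment with the same endpoints. This can be done by a homotopy that does not increase the length. Along a subsequence, the vertices converge. The limit bouquet has length at most $m$, and it is reached from the nearby terms by a short homotopy that moves the vertices. So the infimum is attained.

Suppose that $m>0$. By the first variation formula, each nonconstant loop of the minimizer is a geodesic loop, and the outgoing unit vectors at the base point add up to zero. If only one loop is nonconstant, it is a closed geodesic. Otherwise we have four unit vectors in a plane whose sum is zero. Such vectors form two pairs of opposite vectors. Joining the four ends according to this pairing, we obtain one or two closed geodesics of total length $m$. Both cases contradict $m<\ell$.
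\end{proof}

\subsection{The degree and the theta relation}

Let $c$ be a loop with $|c|<\ell$. Applying Lemma \ref{lem:bouquet} to $c$ and a constant loop, we get a short homotopy from $c$ to a point. It defines a map from a disk to $S^2$ with boundary $c$. For a point $q$ not on $c$, let
\[W_q(c)\in\Z_2\]
be the mod $2$ degree of this map at $q$.

This number does not depend on the short homotopy. Indeed, two of them glue to a path of loops of length at most $L<\ell$ which starts and ends at constant loops. Birkhoff's minimax theorem \cite{Birkhoff}, see also \cite{Croke}, says that if the map $S^2\to S^2$ defined by such a path has nonzero degree, then there is a nonconstant closed geodesic of length at most $L$. So this degree is zero.

It follows that $W_q$ is invariant under short homotopies that avoid $q$. In particular, it does not depend on the parametrization, and it does not change when we erase a backtrack $\sigma\bar\sigma$. It does not depend on the orientation either.

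\begin{prop}\label{prop:degree}
The degree $W_q$ has the following properties.
\begin{enumerate}[label=\alph*)]
\item (Theta relation) Let $\sigma_1,\sigma_2,\sigma_3$ be paths with the same initial point and the same final point, avoiding $q$. If $|\sigma_1|+|\sigma_2|+2|\sigma_3|<\ell$, then
\[W_q(\sigma_1\bar\sigma_2)=W_q(\sigma_1\bar\sigma_3)+W_q(\sigma_3\bar\sigma_2).\]
\item (Locality) There exists $\rho>0$ such that $W_q(c)=0$ whenever $|c|<\ell$ and $c$ lies in a metric ball of radius at most $\rho$ that does not contain $q$.
\item (Jump) If $c$ is simple and $|c|<\ell$, then $W_q(c)=1$ for all $q$ on one side of $c$ and $W_q(c)=0$ for all $q$ on the other side.
\end{enumerate}
\end{prop}

\begin{proof}
For a), we contract the bouquet $(\sigma_1\bar\sigma_3,\sigma_3\bar\sigma_2)$ by Lemma \ref{lem:bouquet}. This gives short contractions of the two loops and of their concatenation $\sigma_1\bar\sigma_3\sigma_3\bar\sigma_2$. The degree of the third contraction is the sum of the other two. It remains to erase the backtrack $\bar\sigma_3\sigma_3$.

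For b), we note that the radial contraction of a sufficiently small ball does not increase lengths. For c), the only classes in $H_2(S^2,c;\Z_2)$ with boundary $[c]$ are those of the two disks bounded by $c$.
\end{proof}

When we apply the theta relation, we refer to $\sigma_3$ as the \emph{doubled} path.

\subsection{The tangle of order $\ell/2$}

\begin{proof}[Proof of Theorem \ref{thm:fillings}(a)]
We call a polygon $P$ with $|\partial P|<\ell/2$ small if $W_q(\partial P)=1$ for $q\in\inte P$. Properties (T1) and (T3) follow from Proposition \ref{prop:degree}b) and c).

Suppose that a theta graph with edges $\sigma_1,\sigma_2,\sigma_3$ has small faces $P_1,P_2,P_3$. The number $|\sigma_1|+|\sigma_2|+2|\sigma_3|$ is the sum of the perimeters of two faces, so it is less than $\ell$. By the theta relation, $\sum_iW_q(\partial P_i)=0$ for every $q$ off the graph. But $q$ lies in exactly one face, so this sum equals $1$. This contradiction proves (T2), and Proposition \ref{prop:tangle} applies.
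\end{proof}

\section{The area of the sphere}

\subsection{Distance circles}

Fix $o\in S^2$ and write $f=d(o,\cdot)$ and $W=W_o$. By a theorem of Fiala and Hartman \cite{Hartman}, see also \cite[Chapter 4]{SST}, for almost every $t>0$ the level set $\{f=t\}$ is a finite disjoint union of piecewise smooth simple closed curves, and it is the boundary of $\{f\le t\}$. We call such a number $t$ \emph{regular}. The level set is allowed to be empty. Since $\{f\le t\}$ is connected, the components of $\{f\ge t\}$ are closed disks when $t$ is regular.

Let $L(t)$ be the total length of $\{f=t\}$. By the coarea formula,
\begin{equation}\label{eq:coarea}
\area(S^2)=\int_0^\infty L(t)\,dt.
\end{equation}
For a regular $t$ with $L(t)<\ell$, let $\beta(t)\in\Z_2$ be the sum of $W(c)$ over the components $c$ of $\{f=t\}$. Then $\beta(t)=1$ for small $t>0$ and $\beta(t)=0$ for $t>\max f$.

\subsection{Comparing two levels}

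The next proposition says that $\beta$ cannot change quickly between short levels. The point is that it involves the maximum of the two lengths, and not their sum.

\begin{prop}\label{prop:levels}
Let $0<t<t'$ be regular. If
\[\max\{L(t),L(t')\}+4(t'-t)<\ell,\]
then $\beta(t)=\beta(t')$.
\end{prop}

\begin{proof}
Set $p=\max\{L(t),L(t')\}$ and $\delta=t'-t$. Let $D$ be a component of $\{f\ge t\}$, let $c=\partial D$ and let $R=D\cap\{f\le t'\}$. The boundary of $R$ consists of $c$ and of the components $c_1,\dots,c_n$ of $\{f=t'\}$ contained in $D$, where $n\ge0$. It is enough to show that
\begin{equation}\label{eq:goal}
W(c)=W(c_1)+\dots+W(c_n).
\end{equation}

Choose $\epsilon>0$ such that $p+4\delta+4\epsilon<\ell$ and $3\epsilon<\min\{t,\rho\}$. Triangulate $R$ with edges of length at most $\epsilon$. By locality, $W$ vanishes on the boundary of every triangle. For each vertex $v$, follow a minimizing geodesic from $v$ toward $o$ until it reaches $c$. This gives a path $\sigma_v\subset R$ of length at most $\delta$ from $v$ to a point $\hat v\in c$, which we call the foot of $v$. Fix a point $b\in c$ that is not a foot. All the paths below lie in $R$, so they avoid $o$.

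For an edge $e$ from $u$ to $v$, the path $\pi_e=\bar\sigma_ue\sigma_v$ goes from $\hat u$ to $\hat v$ and has length at most $2\delta+\epsilon$. Let $I_e$ be the arc of $c\setminus\{b\}$ from $\hat u$ to $\hat v$, and define
\[\omega(e)=W(\pi_e\bar I_e)\in\Z_2.\]
This does not depend on the orientation of $e$. If $\hat u\ne\hat v$, let $I_e'$ be the other arc of $c$ from $\hat u$ to $\hat v$. Since $|c|+2|\pi_e|\le p+4\delta+2\epsilon$, the theta relation with $\pi_e$ doubled gives
\begin{equation}\label{eq:otherarc}
W(\pi_e\bar I_e')=\omega(e)+W(c).
\end{equation}

\medskip\noindent\textbf{Step 1: $\omega$ is a cocycle.}
Consider a triangle and name its vertices $u,v,w$ so that $\hat u\le\hat v\le\hat w$ along the interval $c\setminus\{b\}$. There are three paths from $v$ to $\hat v$, namely
\[(vu)\,\sigma_u\,I_{uv},\qquad(vw)\,\sigma_w\,I_{wv},\qquad\sigma_v.\]
With the last one doubled, their total length is at most $p+4\delta+2\epsilon$. Hence
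\[\omega(uv)+\omega(vw)=W\big(\bar\sigma_u\,(uv)(vw)\,\sigma_w\,\bar I_{uw}\big).\]
Next we apply the theta relation to the paths $(uv)(vw)$, $\sigma_uI_{uw}\bar\sigma_w$ and $(uw)$ from $u$ to $w$. With the last one doubled, their total length is at most $p+2\delta+4\epsilon$. Since $W$ vanishes on the boundary of the triangle, we get $\omega(uv)+\omega(vw)=\omega(uw)$. Adding over all triangles,
\begin{equation}\label{eq:stokes}
\sum_{e\subset\partial R}\omega(e)=0.
\end{equation}

\medskip\noindent\textbf{Step 2: the inner boundary.}
If $e\subset c$, then $\pi_e=e$. The loop $\pi_e\bar I_e$ is equal to $c$ for the edge that contains $b$, and it is a backtrack for all other edges. So
\begin{equation}\label{eq:inner}
\sum_{e\subset c}\omega(e)=W(c).
\end{equation}

\medskip\noindent\textbf{Step 3: the outer boundary.}
Fix $i$. Let $v_0,v_1,\dots,v_m=v_0$ be the vertices of $c_i$ in cyclic order. Write $e_j$ for the edge from $v_j$ to $v_{j+1}$ and $\sigma_j=\sigma_{v_j}$. Minimizing geodesics from $o$ to distinct points of $\{f=t'\}$ meet only at $o$. Thus $\sigma_0,\dots,\sigma_{m-1}$ are disjoint arcs crossing the annulus between $c_i$ and $c$. Their feet are therefore distinct and cyclically ordered. They divide $c$ into arcs $J_0,\dots,J_{m-1}$, where $J_j$ goes from $\hat v_j$ to $\hat v_{j+1}$. Exactly one of these arcs contains $b$. So it follows from \eqref{eq:otherarc} that
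\begin{equation}\label{eq:sectors}
\sum_{j=0}^{m-1}W(\pi_{e_j}\bar J_j)=\sum_{j=0}^{m-1}\omega(e_j)+W(c).
\end{equation}

We now choose the starting vertex. The numbers
\[|e_j|-|J_j|-\frac{|c_i|-|c|}{m}\]
add up to zero, so their partial sums form a periodic sequence. Renumber the vertices cyclically so that this sequence is maximal at $v_0$. Then
\begin{equation}\label{eq:cycle}
\sum_{j<k}\big(|e_j|-|J_j|\big)\le\frac km\big(|c_i|-|c|\big)\qquad\text{for }0\le k\le m.
\end{equation}
For $0\le k\le m$, consider the loop
\[\Gamma_k=\bar\sigma_0\;e_0\cdots e_{k-1}\;\sigma_k\;J_k\cdots J_{m-1}.\]
Up to a backtrack, $\Gamma_0$ is $c$ and $\Gamma_m$ is $c_i$. By \eqref{eq:cycle},
\[|\Gamma_k|\le2\delta+|c|+\frac km\big(|c_i|-|c|\big)\le p+2\delta.\]
The loop $\Gamma_{k+1}$ is obtained from $\Gamma_k$ by replacing the path $\sigma_kJ_k$ by the path $e_k\sigma_{k+1}$. Both go from $v_k$ to $\hat v_{k+1}$, and the rest of $\Gamma_k$, reversed, is a third such path. We double $e_k\sigma_{k+1}$, which has length at most $\delta+\epsilon$ however long $J_k$ is. The total length is then at most $|\Gamma_k|+2\delta+2\epsilon<\ell$, and the theta relation yields
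\[W(\Gamma_k)+W(\Gamma_{k+1})=W(\pi_{e_k}\bar J_k).\]
Adding over $k$, we see that the left side of \eqref{eq:sectors} equals $W(c)+W(c_i)$. Therefore
\begin{equation}\label{eq:outer}
\sum_{e\subset c_i}\omega(e)=W(c_i).
\end{equation}
Equations \eqref{eq:stokes}, \eqref{eq:inner} and \eqref{eq:outer} give \eqref{eq:goal}.
\end{proof}

\subsection{The area estimate}

\begin{proof}[Proof of Theorem \ref{thm:area}]
Fix $p\in(0,\ell)$. Let $t_0$ be the supremum of the regular values $t$ such that $L(t)\le p$ and $\beta(t)=1$. This set is nonempty and bounded.

Suppose that $t'$ is regular, $L(t')\le p$ and $t_0<t'<t_0+(\ell-p)/4$. Applying Proposition \ref{prop:levels} with $t$ in the set above and close to $t_0$, we get $\beta(t')=1$. This contradicts the definition of $t_0$. Hence $L>p$ almost everywhere on an interval of length $(\ell-p)/4$. By \eqref{eq:coarea},
\[\area(S^2)=\int_0^\infty\operatorname{meas}\{t\mid L(t)>p\}\,dp\ge\int_0^\ell\frac{\ell-p}{4}\,dp=\frac{\ell^2}{8}.\qedhere\]
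\end{proof}

\section{Generating functions and symplectic embeddings}

In this section, we prove Theorem \ref{thm:ball}. We use the following result.

\begin{theorem}[{\cite[Theorem 1.4]{FR}}]\label{thm:FR}
Let $H$ be a closed hemisphere of the unit sphere. Then $\{(z,\zeta)\in T^*(\inte H)\mid\Vert\zeta\Vert<1\}$ is symplectomorphic to $\inte B(2\pi)$.
\end{theorem}

\subsection{Two facts about a linear equation}

Let $N$ be a compact Riemannian disk with smooth boundary. Fix $\kappa\in(0,1)$ and consider the operator
\[\mathcal L_\epsilon=\epsilon^2\Delta-\kappa^2,\qquad\Delta=\operatorname{div}\operatorname{grad},\quad\epsilon>0.\]
It satisfies the maximum principle. We will use $\epsilon\log w$, where $w>0$ and $\mathcal L_\epsilon w=0$, as a smooth substitute for a distance function, as in Varadhan's work \cite{Varadhan}. The first lemma is the argument behind the Rad\'o--Kneser--Choquet theorem, see \cite{Duren}.

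\begin{lemma}\label{lem:nodal}
Let $v\in C^\infty(N)$ satisfy $\mathcal L_\epsilon v=0$, and suppose that $v$ has at most two zeros on $\partial N$. Then there is no interior point at which both $v$ and $dv$ vanish.
\end{lemma}

\begin{proof}
Suppose that $x$ is such a point. Since $v\not\equiv0$, its zero set near $x$ consists of $k\ge2$ arcs crossing at $x$ \cite[Theorem 2.5]{Cheng}. They bound $2k$ sectors on which the sign of $v$ alternates. By the maximum principle, every component of $\{v>0\}$ and of $\{v<0\}$ meets $\partial N$. But $\partial N\setminus\{v=0\}$ has at most two components. So $\{v>0\}$ and $\{v<0\}$ are both connected.

Take two positive sectors adjacent to the same negative one. Joining them inside $\{v>0\}$, we get a Jordan curve in $\{v>0\}\cup\{x\}$ which separates that negative sector from the other ones. This contradicts the connectedness of $\{v<0\}$.
\end{proof}

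\begin{lemma}\label{lem:gradient}
Let $Q\subset\inte N$ be compact. If $\epsilon$ is small enough, then every positive solution of $\mathcal L_\epsilon w=0$ satisfies $\epsilon\Vert d\log w\Vert<1$ on $Q$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of positive solutions of $\Delta w=\kappa^2w$ on the Euclidean plane with $w(0)=1$. It is compact in $C^2_{loc}$ by the Harnack inequality and the Schauder estimates. Let $M$ be the maximum of $\partial_1w(0)$ on $\mathcal S$, and let $w$ attain it. Normalized translates of $w$ lie in $\mathcal S$. So $Mw-\partial_1w$ is a nonnegative solution that vanishes at the origin, and hence it vanishes identically. Thus $w=e^{Mx_1}h(x_2)$ with $h>0$ and $h''=(\kappa^2-M^2)h$ on $\R$. This forces $M\le\kappa$. By rotational symmetry, $\Vert dw(0)\Vert\le\kappa$ for all $w\in\mathcal S$.

If the lemma is false, there are $\epsilon_n\to0$, points $x_n\in Q$ and positive solutions $w_n$ with $w_n(x_n)=1$ and $\epsilon_n\Vert dw_n(x_n)\Vert\ge1$. By the same interior estimates, a subsequence of the functions $y\mapsto w_n(\exp_{x_n}(\epsilon_ny))$ converges in $C^2_{loc}$ to some $w\in\mathcal S$. Then $\Vert dw(0)\Vert\ge1>\kappa$, a contradiction.
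\end{proof}

\subsection{Construction of the embedding}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
After rescaling the metric, we may assume that $a=2\pi$. Identify $\partial H$ with $\R/2\pi\Z$ and let $d_0$ be the spherical distance. It is smooth on $\inte H\times\partial H$, and it has the following properties.
\begin{enumerate}[label=(H\arabic*)]
\item $\partial_\xi d_0(z,\xi)=-\cos\theta$, where $\theta\in(0,\pi)$ is the angle at $\xi$ between $\partial H$ and the geodesic to $z$.
\item For $z\ne z'$, the function $d_0(z,\cdot)-d_0(z',\cdot)$ takes each value at most twice on $\partial H$. Indeed, by (H1) its only critical points are the two points of $\partial H$ on the great circle through $z$ and $z'$.
\item The map $\xi\mapsto-d_zd_0(z,\xi)$ is a diffeomorphism from $\partial H$ to the unit circle of $T_z^*H$.
\end{enumerate}

\medskip\noindent\textbf{Choice of constants.}
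By Theorem \ref{thm:FR} and compactness, there are a closed spherical cap $K_0\subset\inte H$ and $\mu\in(0,1)$ such that $B(a')$ embeds symplectically into
\[X=\{(z,\zeta)\in T^*(\inte K_0)\mid\Vert\zeta\Vert<1-\mu\}.\]
Let $K\subset\inte H$ be a closed cap that contains $K_0$ in its interior. By (H1), the maximum $\kappa_0$ of $|\partial_\xi d_0|$ on $K\times\partial H$ is less than $1$. Fix $\kappa\in(\kappa_0,1)$. Let $C>0$ bound the Hessian of $d_0(\cdot,\xi)$ on $K$ for all $\xi\in\partial H$. Choose $\tau>0$ smaller than the distance from $K_0$ to $\partial K$ and such that $C\tau<\mu/2$. We set
\[\eta=\frac{\mu\tau}{36}.\]
This number depends only on $a'$. Let $P$ be a $(2\pi,\eta)$-filling. We will embed $X$ into $D^*(\inte P)$.

\medskip\noindent\textbf{Smoothing the boundary.}
Given $\delta>0$, there are a closed disk $N\subset\inte P$ with smooth boundary and a homeomorphism $\iota\colon\partial N\to\partial P$ that moves points by less than $\delta$. Let $d_N$ be the intrinsic distance of $N$. Given $x,y\in\partial N$, join them by a polygonal path in $\inte P$ of length less than $d_N(x,y)+\delta$. Extend it by shortest segments to $\partial P$ and erase its loops. We get a chord, or a single point, of length less than $d_N(x,y)+3\delta$, whose endpoints are within $2\delta$ of $\iota(x)$ and $\iota(y)$.

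Now take $\delta$ small and approximate $\phi\circ\iota$ by a diffeomorphism $\varphi\colon\partial N\to\partial H$. By \eqref{eq:filling} and the uniform continuity of $\phi$, we can arrange that
\begin{equation}\label{eq:lip}
|\varphi(x)-\varphi(y)|\le d_N(x,y)+2\eta\qquad\text{for all }x,y\in\partial N.
\end{equation}
Let $r$ be the distance to $\partial N$. Choose $r_0\in(0,\eta]$ such that $\{r\le r_0\}$ is a collar on which $r$ is smooth, and let $Q=\{r\ge r_0/2\}$. For $x\in\partial Q$, we denote by $\bar x$ the nearest point of $\partial N$.

\medskip\noindent\textbf{The generating function.}
For $z\in\inte H$, let $b_z=d_0(z,\varphi(\cdot))\colon\partial N\to\R$, and let $w_z$ solve the Dirichlet problem
\[\mathcal L_\epsilon w_z=0\ \text{ in }N,\qquad w_z=e^{b_z/\epsilon}\ \text{ on }\partial N.\]
The function $w_z(x)$ is positive and smooth in $(x,z)$. We define
\[U(x,z)=\epsilon\log w_z(x).\]
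We claim that the following facts hold for sufficiently small $\epsilon$.
\begin{enumerate}[label=(\arabic*)]
\item For $x\in Q$, the map $z\mapsto d_xU(x,z)$ is an injective immersion of $\inte H$ into the open unit disk of $T_x^*N$.
\item For $x\in\partial Q$ and $z\in K$, we have $|U(x,z)-d_0(z,\varphi(\bar x))|\le9\eta$.
\item For $x\in\partial Q$ and $z\in K_0$, we have $\Vert d_zU(x,z)-d_zd_0(z,\varphi(\bar x))\Vert<\mu$.
\end{enumerate}

\begin{proof}[Proof of the Claims]
The bound $\Vert d_xU\Vert<1$ follows from Lemma \ref{lem:gradient}. Suppose that $d_xU(x,z)=d_xU(x,z')$ with $z\ne z'$, and let $k=w_z(x)/w_{z'}(x)$. The solution $w_z-kw_{z'}$ vanishes at $x$ together with its differential. Its zeros on $\partial N$ are the points where $b_z-b_{z'}=\epsilon\log k$, and by (H2) there are at most two. This contradicts Lemma \ref{lem:nodal}.

Similarly, suppose that $\partial_ed_xU(x,z)=0$ for a nonzero vector $e\in T_zH$. Let $k=\partial_ew_z(x)/w_z(x)$. The solution $\partial_ew_z-kw_z$ vanishes at $x$ together with its differential. Its zeros on $\partial N$ are the points where $\partial_eb_z=\epsilon k$, and by (H3) there are at most two. This again contradicts Lemma \ref{lem:nodal}, proving (1).

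Now let $z\in K$. By \eqref{eq:lip}, the $\kappa_0$-Lipschitz function
\[x\mapsto\min_{y\in\partial N}\big(b_z(y)+\kappa_0d_N(x,y)\big)\]
differs from $b_z$ by at most $2\eta$ on $\partial N$. Smoothing it, we get $\psi\in C^\infty(N)$ such that $\Vert d\psi\Vert<\kappa$ on $N$ and $|\psi-b_z|<3\eta$ on $\partial N$. The same $\psi$ works for all nearby $z$. So finitely many such functions are enough for all of $K$, and $\epsilon$ can be chosen uniformly below.

For any smooth function $h$,
\[\mathcal L_\epsilon e^{h/\epsilon}=\big(\Vert dh\Vert^2-\kappa^2+\epsilon\Delta h\big)e^{h/\epsilon}.\]
For small $\epsilon$, this is negative on $N$ when $h=\psi$, and it is positive on the collar when $h=\psi-3r$. By the maximum principle,
\begin{align*}
w_z&\le e^{(\psi+3\eta)/\epsilon}&&\text{on }N,\\
w_z&\ge e^{(\psi-3\eta)/\epsilon}\big(e^{-3r/\epsilon}-e^{-3r_0/\epsilon}\big)&&\text{on }\{r\le r_0\}.
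\end{align*}
On $\partial Q$ we have $r=r_0/2\le\eta/2$. So $|U(x,z)-\psi(x)|\le5\eta$ there for small $\epsilon$. Since $|\psi(x)-b_z(\bar x)|\le4\eta$ for $x\in\partial Q$, we obtain (2).

Finally, fix $x\in\partial Q$. By the maximum principle, there is a positive measure $\nu$ on $\partial N$, independent of $z$, such that $w_z(x)=\int e^{b_z/\epsilon}\,d\nu$. Let $z(t)$, $0\le t\le\tau$, be a unit speed geodesic starting in $K_0$. It stays in $K$. Denote by $\langle\cdot\rangle$ the average for the probability measure $e^{b_z/\epsilon}\nu/w_z(x)$, and by a prime the derivative in $t$. Then
\[U''=\langle b_z''\rangle+\frac1\epsilon\Big(\langle(b_z')^2\rangle-\langle b_z'\rangle^2\Big)\ge-C.\]
Hence $F(t)=U(x,z(t))-d_0(z(t),\varphi(\bar x))$ satisfies $F''\ge-2C$. By (2), it also satisfies $|F|\le9\eta$. From $F(\tau)\ge F(0)+\tau F'(0)-C\tau^2$ we get
\[F'(0)\le\frac{18\eta}{\tau}+C\tau<\mu.\]
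The initial direction of the geodesic was arbitrary, proving (3).
\end{proof}

Consider the maps on $\inte Q\times\inte K_0$ given by
\[\Psi(x,z)=(x,d_xU(x,z))\in T^*N,\qquad\Phi(x,z)=(z,-d_zU(x,z))\in T^*H.\]
By (1), the mixed Hessian of $U$ is invertible, so both maps are local diffeomorphisms. Moreover, $\Psi$ is injective and takes values in $D^*(\inte P)$. If $\lambda$ denotes the tautological $1$-form, then $\Psi^*\lambda-\Phi^*\lambda=dU$. Thus $\Psi^*\omega_{can}=\Phi^*\omega_{can}$.

Fix $z\in\inte K_0$ and consider the map $Q\to T_z^*H$ given by $x\mapsto-d_zU(x,z)$. By (3) and (H3), its restriction to $\partial Q$ is within $\mu$ of a homeomorphism onto the unit circle. So it has degree $\pm1$ at every $\zeta$ with $\Vert\zeta\Vert<1-\mu$. Its Jacobian does not vanish on the connected set $Q$, so each such $\zeta$ has exactly one preimage, which lies in $\inte Q$. Therefore $\Phi$ restricts to a diffeomorphism $\Phi^{-1}(X)\to X$, and
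\[\Psi\circ\Phi^{-1}\colon X\longrightarrow D^*(\inte P)\]
is a symplectic embedding. Since $B(a')$ embeds into $X$, the theorem follows.
\end{proof}

\begin{thebibliography}{ABHS19}

\bibitem[ABHS17]{ABHS}
A.~Abbondandolo, B.~Bramham, U.~L. Hryniewicz and P.~A.~S. Salom\~ao.
A systolic inequality for geodesic flows on the two-sphere.
\emph{Math. Ann.} 367 (2017), 701--753.

\bibitem[ABHS19]{ABHS2}
A.~Abbondandolo, B.~Bramham, U.~L. Hryniewicz and P.~A.~S. Salom\~ao.
Contact forms with large systolic ratio in dimension three.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019), 1561--1582.

\bibitem[AST94]{AST}
N.~Alon, P.~Seymour and R.~Thomas.
Planar separators.
\emph{SIAM J. Discrete Math.} 7 (1994), 184--193.

\bibitem[BBZ23]{BBZ}
G.~Benedetti, J.~Bimmermann and K.~Zehmisch.
Symplectic capacities of disc cotangent bundles of flat tori.
arXiv:2311.07351.

\bibitem[Bei26]{Beiner}
G.~Beiner.
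Infinite ECH capacities and Anosov flows.
arXiv:2606.28316.

\bibitem[Bir17]{Birkhoff}
G.~D. Birkhoff.
Dynamical systems with two degrees of freedom.
\emph{Trans. Amer. Math. Soc.} 18 (1917), 199--300.

\bibitem[BS26]{BS}
J.~Bimmermann and B.~Sohn.
Hofer--Zehnder capacity as a geodesic selector.
arXiv:2608.20177.

\bibitem[CC92]{CC}
E.~Calabi and J.~Cao.
Simple closed geodesics on convex surfaces.
\emph{J. Differential Geom.} 36 (1992), 517--549.

\bibitem[Che76]{Cheng}
S.-Y. Cheng.
Eigenfunctions and nodal sets.
\emph{Comment. Math. Helv.} 51 (1976), 43--55.

\bibitem[Cro88]{Croke}
C.~B. Croke.
Area and the length of the shortest closed geodesic.
\emph{J. Differential Geom.} 27 (1988), 1--21.

\bibitem[Dur04]{Duren}
P.~Duren.
\emph{Harmonic mappings in the plane}.
Cambridge University Press, 2004.

\bibitem[Fer25]{Fer}
B.~Ferreira.
Systolic inequalities on the sphere from symplectic embeddings.
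arXiv:2506.07674.

\bibitem[FR21]{FR}
B.~Ferreira and V.~G.~B. Ramos.
Symplectic embeddings into disk cotangent bundles.
arXiv:2110.02312.

\bibitem[FRV23]{FRV}
B.~Ferreira, V.~G.~B. Ramos and A.~Vicente.
Gromov width of the disk cotangent bundle of spheres of revolution.
arXiv:2301.08528.

\bibitem[Gro83]{Gromov}
M.~Gromov.
Filling Riemannian manifolds.
\emph{J. Differential Geom.} 18 (1983), 1--147.

\bibitem[Har64]{Hartman}
P.~Hartman.
Geodesic parallel coordinates in the large.
\emph{Amer. J. Math.} 86 (1964), 705--727.

\bibitem[Iva11]{Ivanov}
S.~Ivanov.
Filling minimality of Finslerian 2-discs.
\emph{Proc. Steklov Inst. Math.} 273 (2011), 176--190.

\bibitem[NR02]{NR}
A.~Nabutovsky and R.~Rotman.
The length of the shortest closed geodesic on a 2-dimensional sphere.
\emph{Int. Math. Res. Not.} (2002), no.~23, 1211--1222.

\bibitem[Rot06]{Rot}
R.~Rotman.
The length of a shortest closed geodesic and the area of a 2-dimensional sphere.
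\emph{Proc. Amer. Math. Soc.} 134 (2006), 3041--3047.

\bibitem[RS91]{RS}
N.~Robertson and P.~D. Seymour.
Graph minors. X. Obstructions to tree-decomposition.
\emph{J. Combin. Theory Ser. B} 52 (1991), 153--190.

\bibitem[Sab04]{Sab}
S.~Sabourau.
Filling radius and short closed geodesics of the 2-sphere.
\emph{Bull. Soc. Math. France} 132 (2004), 105--136.

\bibitem[SST03]{SST}
K.~Shiohama, T.~Shioya and M.~Tanaka.
\emph{The geometry of total curvature on complete open surfaces}.
Cambridge University Press, 2003.

\bibitem[ST94]{ST}
P.~D. Seymour and R.~Thomas.
Call routing and the ratcatcher.
\emph{Combinatorica} 14 (1994), 217--241.

\bibitem[Var67]{Varadhan}
S.~R.~S. Varadhan.
On the behavior of the fundamental solution of the heat equation with variable coefficients.
\emph{Comm. Pure Appl. Math.} 20 (1967), 431--455.

\end{thebibliography}

\end{document}
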